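# Vacuum approximation of initial data satisfying the dominant energy condition

Claude

*Autonomous unpublished manuscript*

Cai and Galloway ([CG], Remark 2) described an asymptotically flat metric of nonnegative scalar curvature on $\mathbb R^3$ containing a stable minimal torus, and conjectured that no such metric is scalar flat. Physically, matter can support a stable toroidal horizon, and the conjecture says that vacuum cannot. We show that the conjecture is false, and for a general reason. At the level of initial data, gravitational waves can take the place of matter obeying the dominant energy condition, with no change outside a neighborhood of the matter.

An *initial data set* on $M^n$, $n\ge3$, consists of a Riemannian metric $g$ and a symmetric 2-tensor $k$. Its energy and momentum densities are
$$\mu=\tfrac12\big(R+(\operatorname{tr}k)^2-|k|^2\big),\qquad J=\operatorname{div}k-d\operatorname{tr}k .$$
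It is *vacuum* if $\mu=0$ and $J=0$. It satisfies the *dominant energy condition* if $\mu\ge|J|$. We say that $(g_l,k_l)$ *converges weakly* to $(g,k)$ if $g_l\to g$ uniformly, $k_l\to k$ as distributions, and $\nabla g_l$ and $k_l$ are uniformly bounded. Our main result is the following.

**Theorem 1.** *Let $(g,k)$ be an initial data set on $M^n$, $n\ge3$, and let $\Omega\subset M$ be a compact connected domain with smooth, possibly empty, boundary. Suppose that $\mu\ge|J|$ on $\Omega$, with strict inequality at some point, and that the data are vacuum near $\partial\Omega$. Then $(g,k)$ is a weak limit of smooth initial data sets $(g_l,k_l)$ which are vacuum on $\Omega$ and agree with $(g,k)$ outside $\Omega$ and near $\partial\Omega$. If $k=0$, one can take $k_l=0$.*

No smallness, symmetry or genericity is assumed. Thus two vacuum data sets can be glued in vacuum as soon as they can be glued with matter of this kind. We obtain three further results.

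- On compact subsets of an open manifold, the smooth weak limits of vacuum data are *exactly* the data satisfying the dominant energy condition (Theorem 2).
- Every flat 2-torus occurs as a locally least area surface in a scalar flat, asymptotically flat $\mathbb R^3$ (Theorem 3).
- Vacuum data extend in vacuum, with arbitrary topology, across any closed boundary on which one null expansion is positive (Theorem 4). In particular, every subextremal Kerr black hole arises from vacuum data on $\mathbb R^3$.

That short gravitational waves behave like matter is an old idea; see Choquet-Bruhat [CB] and Green and Wald [GW]. Burnett [B] conjectured that the weak limits of vacuum spacetimes are the solutions of the Einstein–massless Vlasov system. The constructions known to us assume symmetry, smallness or a special null dust structure; see [LR] and the survey [HL]. The closest is that of Touati [T], who solves the constraints near flat space by data approximating null dust. For $k=0$, Lohkamp [L] showed that a $C^0$-small local deformation can lower the scalar curvature to any prescribed function, up to a small error, and Gromov [Gr] showed that $R\ge0$ survives $C^0$ limits.

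Localized vacuum gluing is due to Corvino [Co], Corvino and Schoen [CS], and Chruściel and Delay [CD]. It is obstructed by Killing initial data, which are excluded by hypothesis in [CIP]. The idea of using gravitational waves to overcome this obstruction is due, near flat data, to Czimek and Rodnianski [CR]; see also [MOT].

The proof of Theorem 1 runs as follows. We cut the support of the matter into small cells and place one short wave in each. The resulting data have constraints which are bounded and tend weakly to zero. This error is removed by an elliptic correction, which is cut off in a collar of $\partial\Omega$. Both operations have finite dimensional obstructions. Unique continuation shows that all of them can be cancelled by adjusting the wave amplitudes in one ball where $\mu>|J|$, and Schauder's fixed point theorem makes the adjustment.

All data are smooth. We use $\pi=k-(\operatorname{tr}k)g$ in place of $k$ and write
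$$\Phi(g,\pi)=(\mu,J)=\Big(\tfrac12\big(R+\tfrac1{n-1}(\operatorname{tr}\pi)^2-|\pi|^2\big),\ \operatorname{div}\pi\Big).$$
Unmarked derivatives, norms and integrals refer to $g$, which also identifies vectors with covectors. For bounded sequences of tensors, $\rightharpoonup$ denotes weak-$*$ convergence in $L^\infty$.

Let $h$ and $p$ be symmetric 2-tensors. In an orthonormal frame put
$$\Gamma^c_{ab}=\tfrac12(\nabla_ah_{bc}+\nabla_bh_{ac}-\nabla_ch_{ab}),\qquad q=\Gamma^c_{ad}\Gamma^d_{ac}-\Gamma^c_{cd}\Gamma^d_{aa},$$
and define the quadratic expression $Q(\nabla h,p)=(Q_0,Q_1)$ by
$$Q_0=\tfrac12\big(|p|^2-\tfrac1{n-1}(\operatorname{tr}p)^2-q\big),\qquad Q_1(X)=\tfrac12\langle p,\nabla_Xh\rangle .$$

Suppose that $\nabla h=\xi\otimes a$ at a point, with $\xi\ne0$, and let $a'$ be the restriction of $a$ to $\xi^\perp$. Substitution gives $q=\frac14|\xi|^2\big((\operatorname{tr}a')^2-|a'|^2\big)$. If moreover $\operatorname{tr}a'=0$ and $p(\xi,\cdot)=0$, and $p'$ is the trace-free part of $p|_{\xi^\perp}$, then
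$$Q=\Big(\tfrac18|\xi|^2|a'|^2+\tfrac12|p'|^2,\ \ \tfrac12\langle p',a'\rangle\,\xi\Big).\tag1$$
In particular $Q_0\ge|Q_1|$ in this case.

**Lemma 1.** *Suppose $(g_l,\pi_l)=(g+h_l,\pi+p_l)$ converges weakly to $(g,\pi)$, and $\Phi(g_l,\pi_l)$ is uniformly bounded. Then*
$$\Phi(g_l,\pi_l)+Q(\nabla h_l,p_l)\rightharpoonup\Phi(g,\pi).$$

*Proof.* Let $\Gamma$ now be the exact difference between the connections of $g_l$ and $g$. Then
$$R(g_l)=g_l^{ab}\big(\mathrm{Ric}_{ab}+\Gamma^c_{ad}\Gamma^d_{bc}-\Gamma^c_{cd}\Gamma^d_{ab}\big)+\operatorname{div}_{g_l}Z_l,\tag2$$
where
$$Z_l^c=g_l^{ab}\Gamma^c_{ab}-g_l^{cb}\Gamma^a_{ab}=(\operatorname{div}h_l-d\operatorname{tr}h_l)^c+O(|h_l||\nabla h_l|).$$
Since $Z_l\rightharpoonup0$, integrating (2) against a test function and $dV_{g_l}$ shows that $R(g_l)-q(\nabla h_l)\rightharpoonup R(g)$. Expanding the terms quadratic in $\pi_l$ gives the assertion for $\mu$.

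For a compactly supported vector field $X$, the momentum density $J_l$ satisfies
$$\int J_l(X)\,dV_{g_l}=-\tfrac12\int\langle\pi_l,\mathcal L_Xg_l\rangle_{g_l}\,dV_{g_l},$$
and $\mathcal L_Xg_l=\mathcal L_Xg+\nabla_Xh_l+O(|h_l|)$. The right side is therefore $\int J(X)-\frac12\int\langle p_l,\nabla_Xh_l\rangle+o(1)$. $\square$

The next lemma supplies the waves. Call a pair $T=(\rho,j)$, consisting of a function and a 1-form, *dominant* if $\rho\ge|j|$.

**Lemma 2.** *Let $T_0,\dots,T_d$ be continuous dominant pairs with compact support in an open set $V\subset M$. There are smooth data $(g_l^\theta,\pi_l^\theta)$, $l=1,2,\dots$, depending continuously in $C^\infty$ on $\theta$ in the simplex $\{\theta_i\ge0,\ \sum\theta_i=1\}$, with the following properties.*

1. *They agree with $(g,\pi)$ outside a compact subset of $V$.*
2. *On $V$, the tensors $\nabla g_l^\theta$, $\pi_l^\theta-\pi$ and $\Phi(g_l^\theta,\pi_l^\theta)-\Phi(g,\pi)$ are bounded independently of $l$ and $\theta$.*
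3. *If $\theta(l)\to\theta$, then $(g_l^{\theta(l)},\pi_l^{\theta(l)})$ converges weakly to $(g,\pi)$, and*
$$\Phi(g_l^{\theta(l)},\pi_l^{\theta(l)})\rightharpoonup\Phi(g,\pi)-\sum\theta_iT_i .$$

*If the 1-form parts of the $T_i$ vanish, then $\pi^\theta_l=\pi$.*

*Proof.* It suffices to treat large $l$. Cover the supports of the $T_i$, up to a null set, by finitely many disjoint open cells in $V$ of diameter less than $1/l$, each lying in a chart of a fixed finite atlas. Cut each cell into $d+1$ open pieces of equal volume, numbered $0,\dots,d$.

Consider the $i$-th piece of a cell, and fix a point $x_0$ in it. Write $T_i(x_0)=(\rho,\sigma\xi)$ with $|\xi|=1$ and $|\sigma|\le\rho$. Let $\varphi$ be a linear function of the coordinates with $d\varphi(x_0)=\xi$. Since $n\ge3$, there is a smooth symmetric tensor $P$ near $x_0$ with
$$|P|=1,\qquad \operatorname{tr}P=0,\qquad P(\nabla\varphi,\cdot)=0 .$$
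The derivatives of $\varphi$ and $P$ can be bounded independently of $l$ and of the piece. Let $0\le\eta\le1$ be a cutoff function supported in the piece and equal to $1$ on all but a fraction $1/l$ of its volume. Define $\alpha$ and $\beta$ by
$$\tfrac14\alpha\pm\tfrac12\beta=\sqrt{(d+1)(\rho\pm\sigma)} .$$
They are uniformly bounded, and $\beta=0$ if $\sigma=0$. Put $z=P(\nabla\eta,\cdot)$, which is orthogonal to $d\varphi$, and set
$$h=\frac{\alpha\eta}{\lambda}\sin(\lambda\varphi)P,\qquad p=\beta\eta\cos(\lambda\varphi)P-\frac{\beta\sin(\lambda\varphi)}{\lambda|d\varphi|^2}\,(d\varphi\otimes z+z\otimes d\varphi).$$
On this piece we take $(g_l^\theta,\pi_l^\theta)=(g,\pi)+\sqrt{\theta_i}\,(h,p)$. The frequency $\lambda=\lambda_l$ is chosen last.

Fix $l$ and let $\lambda\to\infty$. Then $\operatorname{tr}h=0$ and, up to errors $O(\lambda^{-1})$,
$$\operatorname{div}\operatorname{div}h=\alpha\eta\cos(\lambda\varphi)\langle d\varphi,\operatorname{div}P\rangle,\qquad \operatorname{div}p=\beta\eta\cos(\lambda\varphi)\operatorname{div}P .$$
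No derivative of $\eta$ appears in these leading terms. The remaining terms in $\Phi(g_l^\theta,\pi_l^\theta)-\Phi(g,\pi)$ are at most
$$C\big(1+|\nabla h|^2+|p|^2+|h||\nabla^2h|+|h||\nabla p|\big).$$
For large $\lambda$ this is bounded independently of $l$. This proves property 2.

By (1), up to errors $O(1/l)$ and $O(\lambda^{-1})$,
$$Q(\nabla h,p)=\eta^2\cos^2(\lambda\varphi)\Big(\tfrac18\alpha^2+\tfrac12\beta^2,\ \tfrac12\alpha\beta\,\xi\Big)=(d+1)\,\eta^2\big(1+\cos2\lambda\varphi\big)\,T_i .$$
Choose $\lambda_l$ so large that $h$ and the $O(\lambda^{-1})$ errors are below $1/l$. Require also that, for each $i$, the oscillating terms in $p$ and $Q$ have total integral less than $1/l$ against the first $l$ members of a countable dense subset of $L^1$. Then the data converge weakly. Since the $i$-th pieces fill the fraction $1/(d+1)$ of each cell, $Q$ converges weakly to $\sum\theta_iT_i$. Property 3 now follows from Lemma 1. $\square$

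To remove the remaining error we use a deformation of the type introduced in [CS] and [EHLS]. Let $v=(w,Y)$ consist of a function and a vector field, and put $\mathcal DY=\mathcal L_Yg-(\operatorname{div}Y)g$. For any data $(g',\pi')$ define
$$D_v(g',\pi')=\big(e^{2w}g',\ e^w\sigma\big),\qquad \sigma=\pi'+\mathcal DY .$$
It is important that $\mathcal D$ is formed with the fixed metric $g$. If $(\tilde\mu,\tilde J)$ are the densities of the new data, the conformal transformation laws give
$$\begin{aligned}
e^{2w}\tilde\mu&=\tfrac12R'-(n-1)\Delta w-\tfrac{(n-1)(n-2)}2|dw|^2+\tfrac12\big(\tfrac1{n-1}(\operatorname{tr}\sigma)^2-|\sigma|^2\big),\\
e^{w}\tilde J&=\operatorname{div}\sigma+(n-1)\,\sigma(\nabla w,\cdot)-(\operatorname{tr}\sigma)\,dw,
\end{aligned}\tag3$$
where all operations on the right refer to $g'$. Denote this pair by $\Psi(g',\pi';v)$. Then
$$\Psi(g',\pi';v)=\Phi(g',\pi')+L'v+G'(v),\tag4$$
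with the following structure.

- $L'$ is a linear second order operator. Its leading coefficients are smooth functions of $g'$. Its other coefficients are affine in $(\nabla g',\pi')$, with coefficients smooth in $g'$.
- $G'(v)$ is a quadratic form in $\nabla v$, with coefficients smooth in $g'$.

Write $L$ for $L'$ when $(g',\pi')=(g,\pi)$. Since $\operatorname{div}\mathcal DY=\Delta Y+\mathrm{Ric}(Y)$, the principal part of $L$ is $(-(n-1)\Delta w,\Delta Y)$. Thus $L$ is elliptic, and so is $L'$ when $g'$ is uniformly close to $g$. By Aronszajn's theorem [A], a solution of $L^*\xi=0$ on a connected open set which vanishes on a nonempty open subset vanishes identically.

Assume now the hypotheses of Theorem 1. Choose a collar $\{0\le t\le4\}$ of $\partial\Omega=\{t=0\}$ in $\Omega$, near which the data are vacuum. Put
$$U=\{0<t<1\},\qquad A=\{2<t<3\},\qquad V=\Omega\setminus\{t\le4\}.$$
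Let $\chi$ be a smooth function on $\Omega$ which is $0$ on $\{t\le7/3\}$ and $1$ outside $\{t<8/3\}$. Let $B\subset V$ be a ball on whose closure $\mu>|J|$.

Let $\mathcal K$ be the kernel on $A$ of the formal adjoint of the linearization $D\Phi$ at $(g,\pi)$. This is the space of Killing initial data. It is finite dimensional, and its elements are smooth on $\bar A$. On $A$ we have $Lv=D\Phi(2wg,\,w\pi+\mathcal DY)$, so
$$L^*\Xi=0\qquad\text{for all }\Xi\in\mathcal K.\tag5$$
If $\partial\Omega$ is empty, then $U$ and $A$ are empty, $\mathcal K=0$, and the steps concerning them are omitted.

The following is the localized deformation theorem of [CS] and [CD, Section 5]; see also [CH], and [Co] for the case $\pi=0$. These results solve the constraints modulo a finite dimensional space which pairs nondegenerately with $\mathcal K$.

**Lemma 3.** *There are an integer $N$, a constant $C$ and a $C^N(\bar A)$-neighborhood of $(g,\pi)$ with the following property. To each smooth $(g',\pi')$ in this neighborhood with $\Phi(g',\pi')$ supported in $\{7/3\le t\le8/3\}$, one can assign smooth tensors $(h,p)$ on $\bar A$, vanishing to infinite order on $\partial A$, such that:*

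1. *the assignment is continuous from $C^N$ to $C^2$, and $\|(h,p)\|_{C^2}\le C\|(g'-g,\pi'-\pi)\|_{C^N}$;*
2. *$(g'+h,\pi'+p)$ is vacuum provided that $\int_A\langle\Xi,\Phi(g'+h,\pi'+p)\rangle=0$ for all $\Xi\in\mathcal K$.*

*If $\pi=\pi'=0$, one can take $p=0$.*

Fix $s>n$. Let $W$ be the space of $v\in W^{2,s}(\Omega)$ vanishing on $\partial\Omega$, and define $F:W\to\mathcal K^*$ by
$$F(v)(\Xi)=\int_A\langle\Xi,L(\chi v)\rangle .$$
The next lemma says that sources in $B$ and $U$ control every linear obstruction. Sources in $U$ cost nothing, since that part of the solution will be discarded.

**Lemma 4.** *There are finite dimensional spaces $\mathcal E_B$ and $\mathcal E_U$ of smooth pairs, compactly supported in $B$ and $U$ respectively, such that, with $\mathcal E=\mathcal E_B\oplus\mathcal E_U$, the map*
$$\mathcal A:W\times\mathcal E\to L^s(\Omega)\times\mathcal K^*,\qquad\mathcal A(v,E)=(Lv+E,\ F(v))$$
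*has a bounded linear right inverse.*

*Proof.* The map $v\mapsto(Lv,F(v))$ is Fredholm. It therefore suffices to show that the range of $\mathcal A$ has trivial annihilator when $E$ runs over all of $C_c^\infty(B\cup U)$. Suppose that $\xi\in L^{s/(s-1)}$ and $\Xi\in\mathcal K$ satisfy
$$\int_\Omega\langle\xi,Lv+E\rangle+\int_A\langle\Xi,L(\chi v)\rangle=0$$
for all $v$ and $E$. Then $\xi=0$ on $B\cup U$.

If $v$ is compactly supported in $\{0<t<3\}$, then $\chi v$ is compactly supported in $A$, and the second integral vanishes by (5). So $L^*\xi=0$ on $\{0<t<3\}$. Each component of this set meets $U$, so $\xi=0$ there.

If $v$ is compactly supported in the connected set $\Omega\setminus\{t\le2\}$, then $(1-\chi)v$ is compactly supported in $A$, and the second integral equals $\int_A\langle\Xi,Lv\rangle$. So $\xi+\mathbf 1_A\Xi$ is a weak, hence smooth, solution of the adjoint equation on this set. It vanishes on $B$, and therefore everywhere. Since $\xi=0$ on $A$, we conclude that $\Xi=0$ and $\xi=0$. $\square$

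*Proof of Theorem 1.* Let $\mathcal I$ be a right inverse as in Lemma 4. Choose a simplex in $\mathcal E_B$ containing $0$ in its interior, with vertices $E_0,\dots,E_d$ so small that the pairs $T_i=\Phi(g,\pi)|_\Omega-E_i$ are dominant. Apply Lemma 2 to these pairs on $V$.

For small $E=E_B+E_U\in\mathcal E$, write $(g_l^E,\pi_l^E)$ for the data whose parameter $\theta$ is given by the barycentric coordinates of $E_B$. Along any sequence $E(l)\to E$ we then have, on $\Omega$,
$$\Phi(g_l^{E(l)},\pi_l^{E(l)})\rightharpoonup E_B .\tag6$$
For a large constant $\Lambda$ and a small $\delta>0$, chosen below in this order, let
$$\mathcal C=\{(v,E)\in W\times\mathcal E:\ \|v\|_{W^{2,s}}\le\Lambda,\ \ \|v\|_{C^1}+|E|\le\delta\}.$$
This set is convex, and it is compact in the topology of $C^1\times\mathcal E$. In that topology, convergence in $\mathcal C$ implies weak convergence in $W^{2,s}$. Constants $C$ below are independent of $l$, $\Lambda$ and $\delta$.

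We first describe the obstruction in the collar. Let $\mathcal S\subset\mathcal C$ be the closed subset on which $\Psi(g,\pi;v)=0$ in $\{1<t<4\}$. By (4), this equation is semilinear and elliptic, and it is solved by $v=0$. Interior estimates show that on $\mathcal S$ the function $v$ is smooth near $\bar A$, that $\|v\|_{C^{N+1}(\bar A)}\le C\delta$, and that $C^1$ convergence implies smooth convergence on $\bar A$.

For such $v$, the data $D_{\chi v}(g,\pi)$ are vacuum on $A$ outside $\{7/3\le t\le8/3\}$. So for small $\delta$, Lemma 3 assigns to them a correction $(h,p)$ with $\|(h,p)\|_{C^2}\le C\delta$. Define a continuous map $\mathcal O:\mathcal S\to\mathcal K^*$ by
$$\mathcal O(v)(\Xi)=\int_A\big\langle\Xi,\ \Phi\big(D_{\chi v}(g,\pi)+(h,p)\big)\big\rangle .$$
The second factor in the integrand is $L(\chi v)+D\Phi(h,p)+O(\delta^2)$. Since $(h,p)$ vanishes to infinite order on $\partial A$, we have $\int_A\langle\Xi,D\Phi(h,p)\rangle=0$. Hence $|\mathcal O-F|\le C\delta^2$ on $\mathcal S$. By Tietze's theorem, $\mathcal O-F$ extends to a continuous map $\mathcal N:\mathcal C\to\mathcal K^*$ with $|\mathcal N|\le C\delta^2$.

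We now solve the two equations
$$\Psi(g_l^E,\pi_l^E;v)+E_U=0,\qquad F(v)+\mathcal N(v,E)=0 .\tag7$$
Let $L_l^E$ and $G_l^E$ be the operators in (4) for the data $(g_l^E,\pi_l^E)$, and put
$$\mathcal R_l(v,E)=\Phi(g_l^E,\pi_l^E)-E_B+(L_l^E-L)v .$$
Then every fixed point of
$$\Theta_l(v,E)=-\mathcal I\big(\mathcal R_l(v,E)+G_l^E(v),\ \mathcal N(v,E)\big)$$
solves (7). We claim that $\Theta_l$ maps $\mathcal C$ to itself for large $l$.

First, $|G_l^E(v)|\le C\delta^2$. The leading coefficients of $L_l^E-L$ tend uniformly to zero, and its other coefficients are bounded. So Lemma 2 gives
$$\|\mathcal R_l\|_{L^s}\le C+o(1)\Lambda\qquad\text{on }\mathcal C .$$
We can therefore fix $\Lambda$, independently of $\delta\le1$, so that $\Theta_l$ preserves the $W^{2,s}$ bound for large $l$.

Second, $\mathcal R_l(v_l,E(l))\to0$ weakly in $L^s$ for every sequence $(v_l,E(l))$ in $\mathcal C$. To see this, pass to a subsequence converging in $C^1\times\mathcal E$. The first two terms of $\mathcal R_l$ are handled by (6). The second order part of $(L_l^{E(l)}-L)v_l$ tends to zero in $L^s$. Its lower order coefficients tend weakly to zero, because they are affine in $(\nabla g_l^{E(l)},\pi_l^{E(l)})$, and they multiply the uniformly convergent quantities $v_l$ and $\nabla v_l$.

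Since $s>n$, the operator $\mathcal I$ is compact as a map into $C^1\times\mathcal E$. It follows that
$$\sup_{\mathcal C}\|\Theta_l\|_{C^1\times\mathcal E}\le o(1)+C\delta^2\qquad(l\to\infty).$$
This is at most $\delta$ if $\delta$ is small and $l\ge l_0(\delta)$, which proves the claim.

For fixed $l$, the argument of $\mathcal I$ is a weakly continuous function on $\mathcal C$, so $\Theta_l$ is continuous. By Schauder's theorem it has a fixed point $(v,E)$.

By (7) and elliptic regularity, $v$ is smooth in the interior of $\Omega$, and $D_v(g_l^E,\pi_l^E)$ is vacuum on $\Omega\setminus\{t\le1\}$. On $\{1<t<4\}$ there are no waves and no sources, so $(v,E)\in\mathcal S$. The second equation in (7) then says that $\mathcal O(v)=0$. By Lemma 3, the data equal to

- $D_v(g_l^E,\pi_l^E)$ on $\Omega\setminus\{t<3\}$,
- $D_{\chi v}(g,\pi)+(h,p)$ on $A$,
- $(g,\pi)$ on the rest of $M$

are smooth, and they are vacuum on $\Omega$. Let $\delta\to0$, and choose $l\ge l_0(\delta)$ tending to infinity. Then $v\to0$ in $C^1$ and $(h,p)\to0$ in $C^2$, so these data converge weakly to $(g,\pi)$.

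If $k=0$, run the same argument with $Y=0$, with scalar sources $E$, and with the scalar elements of $\mathcal K$. The waves and the corrections then have $p=0$, and the momentum constraint holds identically. $\square$

The energy condition cannot be weakened. When nothing is prescribed at the boundary, it is the only condition needed.

**Theorem 2.** *An initial data set $(g,k)$ on a connected noncompact manifold satisfies the dominant energy condition if and only if, on every relatively compact open set, it is a weak limit of vacuum initial data sets.*

*Proof.* Suppose $\mu\ge|J|$, and let $M_0$ be open and relatively compact. Choose a compact connected domain $\Omega$ containing $\bar M_0$ in its interior, a ball $U\subset\Omega\setminus\bar M_0$, and a cutoff $0\le\zeta\le1$ supported in the interior of $\Omega$ and equal to $1$ on $M_0$. By unique continuation, $(v,E)\mapsto Lv+E$ is onto $L^s(\Omega)$ when $E$ ranges over a suitable finite dimensional subspace of $C_c^\infty(U)$.

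Apply Lemma 2 with $d=0$ and $T_0=\zeta\,\Phi(g,\pi)$. The fixed point argument above, with $B$, $A$ and $\mathcal K$ omitted, solves
$$\Psi(g_l,\pi_l;v)-(1-\zeta)\Phi(g,\pi)+E=0$$
with $v\to0$ in $C^1$. The data $D_v(g_l,\pi_l)$ are vacuum on $M_0$ and converge weakly to $(g,\pi)$.

Conversely, let $(g+h_l,\pi+p_l)$ be vacuum and converge weakly to $(g,\pi)$. By Lemma 1, $Q(\nabla h_l,p_l)\rightharpoonup(\mu,J)$.

We use compensated compactness in the form of [Ge, Theorem 2]. Suppose $u_l\to0$ weakly in $L^2_{\rm loc}$, and $\mathcal Pu_l$ is precompact in $H^{-1}_{\rm loc}$ for a first order operator $\mathcal P$. If a quadratic form with continuous coefficients is nonnegative on the kernel of the principal symbol of $\mathcal P$ at every $\xi\neq0$, then every weak limit of its values on $u_l$ is nonnegative.

Take $u_l=(\nabla h_l,p_l)$. By the Ricci identity, (2) and the constraint equations, each of
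$$\nabla_a\nabla_bh_l-\nabla_b\nabla_ah_l,\qquad\operatorname{div}(\operatorname{div}h_l-d\operatorname{tr}h_l),\qquad\operatorname{div}p_l$$
is the sum of a bounded sequence and the divergence of a sequence tending uniformly to zero. So each is precompact in $H^{-1}_{\rm loc}$. The kernel of the symbol consists of the pairs $(\xi\otimes a,p)$ with $\operatorname{tr}a'=0$ and $p(\xi,\cdot)=0$. By (1), $Q_0+Q_1(X)\ge0$ on this kernel for every vector field $X$ with $|X|\le1$. Hence $\mu+J(X)\ge0$ for all such $X$. $\square$

For the applications we need to open an asymptotically flat end inside matter. By a *Schwarzschild end* we mean an end of the time symmetric slice of a Schwarzschild spacetime of positive mass.

**Lemma 5.** *Suppose that $\mu>|J|$ at a point $x_0$. The data can be changed in an arbitrarily small punctured neighborhood of $x_0$ so that $\mu\ge|J|$ holds there and the puncture becomes a Schwarzschild end. If $k=0$, this is preserved.*

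*Proof.* For $u>0$, (3) shows that the data $(u^{4/(n-2)}g,\ u^{2/(n-2)}\pi)$ satisfy
$$u^{\frac4{n-2}}(\tilde\mu-|\tilde J|)\ge\mu-|J|+u^{-1}\big(-\tfrac{2(n-1)}{n-2}\Delta u-C|\pi||du|\big).\tag8$$
In normal coordinates at $x_0$ let $r=|x|$ and $f=r^{2-n}+r^{5/2-n}$. For small $r$ we have $-\Delta f\ge c\,r^{1/2-n}$ with $c>0$, and $|df|\le Cr^{1-n}$. Take $u=1+\varepsilon\eta f$, where $\eta$ is a cutoff equal to $1$ near $x_0$, with small support. If $\varepsilon$ is small, the right side of (8) is positive on the support of $\eta$. Near $x_0$ its last term is at least $c'r^{-3/2}$, with $c'>0$.

Now interpolate $(g,\pi)$, on $\rho\le r\le2\rho$, to the Euclidean data on $r\le\rho$. The interpolated densities are $O(\rho^{-1})$, and the estimates for $f$ persist. So the right side of (8) remains positive if $\rho$ is small.

On $r\le\rho$, $u$ is a concave increasing function of $y=r^{2-n}$. Cut off its second derivative for large $y$. Then $u$ remains superharmonic, and near $x_0$ it equals $a+br^{2-n}$ with $a,b>0$. This is a Schwarzschild end. $\square$

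We can now answer the question of Cai and Galloway.

**Theorem 3.** *Let $\Sigma$ be any flat 2-torus. There is a complete scalar flat metric on $\mathbb R^3$, Schwarzschild outside a compact set, which contains an isometric copy of $\Sigma\times(-a,a)$ for some $a>0$. In particular, it contains a stable minimal torus which is locally of least area.*

*Proof.* We start from a version of the example in [CG]. Write $\Sigma=\mathbb R^2/\langle e_1,e_2\rangle$. Let $D_i$ be a rotationally symmetric disk of nonnegative curvature which is a product near its boundary, with boundary length $|e_i|$. The quotient of $D_i\times\mathbb R$ by a suitable screw motion is a solid torus with boundary $\Sigma$ and meridian $e_i$.

Gluing the two solid tori gives a metric on $S^3$ with $R\ge0$. It is a flat product near $\Sigma$, and $R>0$ somewhere on each side. By Lemma 5 we may open a Schwarzschild end on one side, and the manifold becomes $\mathbb R^3$.

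Remove a thin product neighborhood of $\Sigma$ and a far part of the end. What remains is two compact connected domains, each satisfying the hypotheses of Theorem 1 with $k=0$. Apply the theorem to both. $\square$

Our last result extends vacuum data with no smallness assumption. Extensions near flat data were constructed by Czimek [Cz] and in [MOT]. Mean curvature is taken to be the divergence of the unit normal.

**Theorem 4.** *Let $\Omega\subset M^n$ be a compact connected domain with nonempty boundary $\Sigma$, and let $(g,k)$ be vacuum data on a neighborhood of $\overline{M\setminus\Omega}$. Let $H$ be the mean curvature of $\Sigma$ for the normal pointing into $\Omega$. Suppose that $H-\operatorname{tr}_\Sigma k>0$ on $\Sigma$, or that $H+\operatorname{tr}_\Sigma k>0$ on $\Sigma$. Then the data on $M\setminus\Omega$ extend to smooth vacuum data on $M$. They also extend to vacuum data on $M\setminus\{x_0\}$, for some $x_0$ interior to $\Omega$, with a Schwarzschild end at $x_0$.*

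*Proof.* By Theorem 1 and Lemma 5, it suffices to find an extension over $\Omega$ which is vacuum near $\Sigma$ and satisfies $\mu\ge|J|$, strictly somewhere. Replacing $k$ by $-k$ if necessary, assume the first inequality.

Extend $(g,k)$ arbitrarily to smooth data on $M$, leaving it unchanged near $\Sigma$. Let $t$ be the distance to $\Sigma$ in $\Omega$. On a collar $0\le t\le a$ the data are vacuum, and the level sets of $t$ satisfy $\vartheta:=H-\operatorname{tr}_\Sigma k\ge\vartheta_0>0$.

Consider the data $(e^{2w}g,\ e^w(k-cg))$, where $w$ and $c$ are functions of $t$ and $w(0)=0$. Put $b=-w'$ and $y=c-b$, and assume $0\le b\le c$. Formula (3), with $\sigma=\pi+(n-1)cg$, gives on the collar
$$m:=\frac{e^{2w}\tilde\mu}{n-1}=b'+Hb-\tfrac{n-2}2b^2-c\operatorname{tr}k+\tfrac n2c^2,\qquad \frac{e^w\tilde J}{n-1}=(c'+cb)\,dt-b\,k(\partial_t,\cdot).$$
Write the last 1-form as $j\,dt+j^\top$, with $j^\top$ tangential. Then
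$$\begin{gathered}
m-j=-y'+\vartheta b+y\big(\tfrac{nc+(n-2)b}2-\operatorname{tr}k\big),\\
m+j\ge b'+c'+c^2-Cc,\qquad |j^\top|\le Cb,
\end{gathered}\tag9$$
with $C$ independent of $b$ and $c$. The dominant energy condition holds if $m\pm j\ge0$ and $(m-j)(m+j)\ge|j^\top|^2$. Let $c_0$ be a large constant.

On $[0,a/2]$ take $b=c=c_0\beta(t)$. Here $\beta$ is smooth and nondecreasing, vanishes for $t\le a/4$, equals $\exp(-1/(t-a/4))$ just to the right of $a/4$, and equals $1$ near $a/2$. Then $m-j\ge\vartheta_0b$. By (9), the energy condition holds provided $2b'+b^2\ge C_1b$, where $C_1=C+C^2/\vartheta_0$. Just to the right of $a/4$ this follows from $\beta'\ge C_1\beta$. Beyond that it follows from $b\ge C_1$, once $c_0$ is large.

On $[a/2,a]$ take $c=c_0$. Let $y$ increase from $0$ to $c_0$, be constant near both endpoints, and satisfy
$$0\le y'\le\tfrac12\vartheta_0c_0+\tfrac14c_0y .$$
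This is possible for large $c_0$, since the solution of the corresponding equation needs only time $O(c_0^{-1}\log c_0)$. By (9), for large $c_0$,
$$m-j\ge-y'+\vartheta_0c_0+\tfrac12c_0y\ge\tfrac12\vartheta_0c_0,\qquad m+j\ge-y'+c_0^2-Cc_0\ge\tfrac12c_0^2 .$$
The product exceeds $C^2c_0^2\ge|j^\top|^2$.

On the rest of $\Omega$ let $w$ be constant and $c=c_0$. There
$$e^{2w}(\tilde\mu-|\tilde J|)\ge\tfrac{n(n-1)}2c_0^2-C(1+c_0),$$
which is positive for large $c_0$. $\square$

We end with several remarks.

1. By Theorem 4, any closed ball in a vacuum data set whose boundary has a positive outward null expansion embeds in a vacuum data set on $\mathbb R^n$ which is Schwarzschild near infinity. The size of the data on the ball is irrelevant.

2. If $M\setminus\Omega$ is an asymptotically flat exterior, the condition $H-\operatorname{tr}_\Sigma k>0$ says that $\Sigma$ is outer trapped. So any strictly outer trapped inner boundary can be filled in vacuum by any compact connected manifold that it bounds. In a subextremal Kerr spacetime, the coordinate spheres between the two horizons are trapped. Hence every such spacetime has a slice, reaching inside the event horizon, which extends to complete vacuum data on $\mathbb R^3$. For slowly rotating black holes, Li and Mei [LM] and Kehle and Unger [KU] construct such data and also show that the black hole forms dynamically. We make no claim about formation.

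3. Some hypothesis on $\Sigma$ is needed in Theorem 4. By the positive mass theorem, the exterior of a sphere in a Schwarzschild slice of negative mass has no vacuum filling.

4. The product neighborhood in Theorem 3 is forced, for a torus locally of least area, by the main theorem of [CG]. The torus is not an outermost horizon, and by Galloway's theorem [Ga] it cannot be one. So it is the outermost condition, and not the absence of matter, that excludes toroidal horizons.

5. Our results concern initial data only. The approximating data have no uniform curvature bound, and we do not prove that their developments exist for a uniform time. Thus Theorem 2 does not settle Burnett's conjecture for spacetimes. We also do not know whether the strict inequality at one point can be dropped from Theorem 1.
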